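# Ramsey–Turán densities and clique factors under $K_p$-independence

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $\varrho_3(6)=1/3$, solving a problem of Erdős, Hajnal, Simonovits, Sós and Szemerédi from 1994. More generally, we construct graphs attaining their conjectured value of the Ramsey–Turán density $\varrho_p(q)$ for all $p$ and $q$. We show that this value is correct whenever $p\le6$, and whenever $q\equiv0,1,2,3\pmod p$. The construction rests on a new theorem of density Hales–Jewett type, in which almost all coordinates of the line move. We also find, for all $r>\ell\ge2$, the asymptotic minimum degree that forces a $K_r$-factor in graphs with sublinear $K_\ell$-independence number. This settles a problem of Nenadov and Pehova.

## 1. Introduction

Let $\alpha_p(G)$ be the largest size of a $K_p$-free vertex set in $G$. Let $\mathrm{RT}_p(n,K_q,m)$ be the largest number of edges in a $K_q$-free graph on $n$ vertices with $\alpha_p\le m$. The *Ramsey–Turán density* is
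$$\varrho_p(q)=\lim_{\alpha\to0}\lim_{n\to\infty}\mathrm{RT}_p(n,K_q,\alpha n)\Big/\binom n2 .$$
For $q>p\ge2$, write $q-1=pt-j$ with $0\le j<p$, and put
$$\lambda^*=t-\frac{2j}{p+j},\qquad \varrho^*_p(q)=1-\frac1{\lambda^*}.$$

### Ramsey–Turán densities

The case $p=2$ was completed in [9], using the Bollobás–Erdős graph [5]. Erdős, Hajnal, Simonovits, Sós and Szemerédi [8] conjectured that $\varrho_p(q)=\varrho_p^*(q)$. They proved this for $j=0$, and proved the upper bound for $q\le p+\min\{5,p\}$. They called the determination of $\varrho_3(5)$ and $\varrho_3(6)$ "one of the most intriguing problems".

Balogh and Lenz [1] showed that $\varrho_p(q)>0$ for $q\ge p+2$. Liu, Reiher, Sharifzadeh and Staden [13] proved the conjectured lower bound for $j\ge p/2$, and determined $\varrho_3(3t+2)$ and $\varrho_4(4t+2)$. They also showed that $\varrho_p(q)>\varrho_p^*(q)$ for infinitely many pairs. The range $0<j<p/2$ calls for Bollobás–Erdős graphs of cross density above $1/2$, and remained open. In its first case the known bounds were $1/4\le\varrho_3(6)\le1/3$.

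**Theorem 1.** Let $q>p\ge2$.

(a) We have $\varrho_p(q)\ge\varrho_p^*(q)$.

(b) Equality holds if $j(p-j)\le p+j$. In particular, it holds for every $q$ when $p\le6$, and for every $p$ when $q\equiv0,1,2,3\pmod p$.

For example, $\varrho_p(2p)=(p-1)/(2p)$ for every $p$, so $\varrho_3(6)=1/3$. We do not determine $\varrho_p(q)$ outside the range in (b).

### Clique factors

Nenadov and Pehova [15] asked which minimum degree forces a $K_r$-factor when $\alpha_\ell(G)=o(n)$. The answer was known for $\ell=2$ [2, 12], for $r\le\ell+2$ [7, 15], and for $\ell\ge3r/4$ by Chang, Han, Kim, Wang and Yang [6]. Han, Hu, Wang and Yang [11] asked whether the following holds, and proved it under a stronger hypothesis of the form $\alpha_\ell(G)\le n^{1-o(1)}$. We set $\varrho_\ell(\ell)=0$.

**Theorem 2.** Let $r>\ell\ge2$ and
$$\delta_0=\max\Big\{1-\frac\ell r,\ \frac1{2-\varrho_\ell(r-1)}\Big\}.$$
For every $\mu>0$ there is $\alpha>0$ such that, for all large $n$ divisible by $r$, every $n$-vertex graph with $\delta(G)\ge(\delta_0+\mu)n$ and $\alpha_\ell(G)\le\alpha n$ has a $K_r$-factor.

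The constructions in [6, 15] show that $\delta_0$ is best possible. Theorem 1 makes it explicit for all $r$ when $\ell\le6$. For instance, $\delta_0=3/5$ for $(r,\ell)=(7,3)$.

### The main tool

**Theorem 3.** Let $P$ be an odd prime and let $\alpha,\varepsilon>0$. If $k$ is a sufficiently large power of $P$, then every $A\subseteq\mathbb Z_P^k$ of density at least $\alpha$ contains a line $\{z+c\mathbf 1_M:c\in\mathbb Z_P\}$ with $|M|\ge(1-\varepsilon)k$.

The density Hales–Jewett theorem [10, 17] gives such a line with $M\ne\emptyset$. Pálvölgyi [16] recently proved a related colouring theorem in Euclidean Ramsey theory.

The construction in [13] places its $p$-cliques on *approximate* regular polygons in a complex sphere. Theorem 3 supplies *exact* regular polygons whose centres are close to the origin. Using these on one side of the graph allows cross densities above $1/2$.

Sections 2 and 3 prove Theorems 3 and 1(a). Sections 4 and 5 prove Theorems 1(b) and 2.

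## 2. Lines in which almost all coordinates move

Put $\Gamma=\mathbb Z_P$ and $\zeta=e^{2\pi i/P}$. Averages and $L^2$-norms on $\Gamma^k$ use the uniform measure. In this section, $k\gg n$ means that $k/n$ is a power of $P$ that is sufficiently large in terms of $n$ and the other fixed parameters.

### 2.1 Fair embeddings

An *embedding* $\phi:\Gamma^n\to\Gamma^k$ is a map
$$\phi(y)=z+\sum_{i=1}^n y_i\mathbf 1_{M_i},\tag{1}$$
where the sets $M_i\subseteq[k]$ are disjoint, possibly empty, and of size at most $k/n$. Its *loss* is $1-\sum_i|M_i|/k$. A composition of embeddings is an embedding, and its loss is at most the sum of their losses. Theorem 3 asks for an embedding of $\Gamma^1$ into $A$ with loss at most $\varepsilon$.

A random map $\phi$ is *fair* if $\phi(y)$ is uniform when $y$ is uniform and independent of $\phi$. If $\phi$ is fair and $\psi$ is fair conditionally on $\phi$, then $\phi\circ\psi$ is fair.

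Let $\mathcal B=(B_1,\dots,B_n)$ be an equipartition of $[k]$. An embedding *follows* $\mathcal B$ if $M_i\subseteq B_i$ for all $i$. *Merging* the blocks means taking $M_i=B_i$ and $z$ uniform. This is fair and has loss zero.

We first show that certain functions can be made almost constant at almost no loss. Identifying coordinates with similar coefficients is an idea used in [4], and obtaining a density increment by tiling with subspaces follows [17].

**Lemma 4.** Fix $n,D,C\in\mathbb N$ and $\varepsilon>0$. Let $k\gg n$, and let $\mathcal B$ be an equipartition of $[k]$ into $n$ blocks. Let $h(x)=\sum_a h_a(x_a)$, where $h_a:\Gamma\to[-k^C,k^C]^D$. Then there is a fair embedding $\phi$ following $\mathcal B$, with expected loss at most $\varepsilon$, such that the range of $h\circ\phi$ always has diameter at most $\varepsilon$.

*Proof.* We describe one round, assuming that the $h_a$ take values in $[-R,R]^D$. Divide $[-R,R]^{PD}$ into at most $\sqrt k$ cubes of side $O(Rk^{-1/(2PD)})$. Put two coordinates in the same *class* if they lie in the same block and their functions $h_a$ lie in the same cube.

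Choose $z\in\Gamma^k$ uniformly. In each class, choose uniformly a largest family of disjoint $P$-sets on each of which $z$ takes all $P$ values. Add empty sets until each block has $k/(Pn)$ sets. These sets and the base point $z$ define an embedding $\Gamma^{k/P}\to\Gamma^k$.

Every point of the image has the same letter counts in each class as $z$. The law of a random image point is also invariant under permutations within classes. Hence the embedding is fair.

A class of size $m$ has $O(\sqrt m)$ unused coordinates in expectation. There are at most $n\sqrt k$ classes, so the expected loss is $O(k^{-1/4})$ by Cauchy–Schwarz.

For each chosen set $M$, the function $c\mapsto\sum_{a\in M}h_a(z_a+c)$ is within $O(Rk^{-1/(2PD)})$ of a constant. After subtracting a constant, we are therefore in the original situation with $k/P$ coordinates and with $R$ replaced by $O(Rk^{-1/(2PD)})$.

After $2PD(C+2)$ rounds we have $R=O(k^{-2})$, so the range has diameter $O(1/k)$. Finally, merge the $n$ blocks. ∎

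A function on $\Gamma^k$ has *degree at most $d$* if it is a linear combination of characters $\zeta^{\xi\cdot x}$ with $|\operatorname{supp}\xi|\le d$. We write $L^{=d}$ for the part of $L$ with $|\operatorname{supp}\xi|=d$. Composition with an embedding does not increase degree. Call $F$ *$d$-structured* if
$$F(x)=L(x)\exp\Big(i\sum_a h_a(x_a)\Big),\qquad \deg L\le d,\quad\|L\|_2\le1,\quad h_a:\Gamma\to[-\pi,\pi].$$

**Lemma 5.** Fix $n,d,m,\varepsilon$. Let $k\gg n$, let $\mathcal B$ be an equipartition into $n$ blocks, and let $F_1,\dots,F_m$ be $d$-structured. Then there is a fair embedding $\phi$ following $\mathcal B$, with expected loss at most $\varepsilon$, such that $\mathbb E_\phi\operatorname{Var}(F_i\circ\phi)\le\varepsilon$ for every $i$.

*Proof.* We first prove a claim. For each $d\ge1$ there is $c=c(d,P)>0$ with the following property. If $k\gg n$ and $L:\Gamma^k\to\mathbb C^m$ has degree at most $d$, then some fair embedding following $\mathcal B$, with any prescribed small expected loss, satisfies
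$$\mathbb E\|(L\circ\phi)^{=d}\|_2^2\le(1-c)\|L^{=d}\|_2^2.\tag{2}$$

We have $(L\circ\phi)^{=d}=(L^{=d}\circ\phi)^{=d}$. So every fair embedding satisfies (2) with $c=0$, and we may assume that $L=L^{=d}$ and $\|L\|_2=1$.

Split each block randomly into $P$ equal sub-blocks, and let $J$ be the union of the first sub-blocks. For a suitable $c>0$, any $d$-set meets $J$ in exactly one point with probability at least $2c$. We can therefore fix a splitting for which $L=L_1+L_2$, where every character in $L_1$ involves exactly one coordinate of $J$, and $\|L_2\|_2^2\le1-2c$.

Merge each sub-block outside $J$. For each of the $P^{(P-1)n}$ points $y$ in the image of this merging, $x\mapsto L_1(x,y)$ is a sum of functions of single coordinates of $x\in\Gamma^J$. These functions are bounded by $k^{d+1}$. Apply Lemma 4 on $\Gamma^J$ to all these sums simultaneously.

We obtain a fair embedding $\phi:\Gamma^{Pn}\to\Gamma^k$ for which $L_1\circ\phi$ is uniformly as close as we wish to a function of degree at most $d-1$. By fairness, $\mathbb E\|L_2\circ\phi\|_2^2\le1-2c$. This gives (2), and (2) persists when we merge down to $n$ variables. The claim follows.

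To prove the lemma, fix nested equipartitions refining $\mathcal B$, with $k\gg k_1\gg k_2\gg\dots\gg n$ parts, and pass through them in turn. First use Lemma 4 to make the $m$ exponential factors almost constant. Then apply (2) repeatedly to the vector of low-degree factors, until its degree-$d$ part has arbitrarily small expected squared norm. Set this part aside. By fairness, later embeddings preserve its expected squared norm. Repeat for degrees $d-1,\dots,1$. What remains is constant, and the number of steps depends only on $P,d,m,\varepsilon$. ∎

### 2.2 Box averages

For $f:\Gamma^k\to[-1,1]$ and disjoint $J_1,\dots,J_s\subseteq[k]$, put
$$\square(f;J_1,\dots,J_s)=\mathbb E_{x,h_1,\dots,h_s}\prod_{e\in\{0,1\}^s}f\Big(x+\sum_i e_ih_i\Big),$$
where $h_i$ is uniform among vectors supported on $J_i$. With the other shifts fixed, this is the squared norm of a function averaged over the coordinates in $J_i$. It is therefore nonnegative, and does not decrease when $J_i$ shrinks.

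We use the standard box Cauchy–Schwarz inequality. Let $X_1,\dots,X_s$ be independent, and let $X_i^0,X_i^1$ be independent copies of $X_i$. If $F$ is real and each $g_i$ is bounded by $1$ and does not depend on $X_i$, then
$$\Big|\mathbb E\,F\prod_i g_i\Big|^{2^s}\le\mathbb E\prod_{e\in\{0,1\}^s}F(X_1^{e_1},\dots,X_s^{e_s}).\tag{3}$$

**Lemma 6.** Let $\phi$ be a fair map of the form (1), with no restriction on the sizes of the $M_a$. Let $I_1,\dots,I_s\subseteq[n]$ be fixed disjoint sets, and suppose that always $M_a\subseteq J_i$ for $a\in I_i$. Then
$$\mathbb E\,\square(f\circ\phi;I_1,\dots,I_s)\ge\square(f;J_1,\dots,J_s)^{2^s}.$$

*Proof.* In the definition of $\square$, fix the best values of the restrictions $(x+h_i)|_{J_i}$. This gives functions $g_i$, bounded by $1$ and independent of the coordinates in $J_i$, with $\mathbb E f\prod g_i\ge\square(f;J_1,\dots,J_s)$. By fairness, composition with $\phi$ preserves this correlation on average. The function $g_i\circ\phi$ does not depend on the variables in $I_i$. Now apply (3), conditionally on the variables outside $\bigcup I_i$, and Jensen's inequality. ∎

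For $0<\theta<1/s$, let
$$U_{s,\theta}(f)=\mathbb E\,\square(f;J_1,\dots,J_s),$$
where the disjoint sets are random: each coordinate independently joins each $J_i$ with probability $\theta$, and joins none with probability $1-s\theta$.

We need one inverse theorem, due to Bhangale, Khot, Liu and Minzer.

**Inverse theorem** ([3, Theorem 1]). *Let $\nu$ be a distribution on a finite set $\Gamma\times\Sigma\times\Phi$ with uniform first marginal. Suppose that the support of each two-coordinate marginal is a connected bipartite graph. For every $\beta>0$ there are $d$ and $\delta>0$ such that the following holds for all $k$. If $f,g,h$ are bounded by $1$ and $|\mathbb E_{\nu^{\otimes k}}f(x)g(y)h(z)|\ge\beta$, then $|\mathbb E fF|\ge\delta$ for some $d$-structured $F$.*

**Lemma 7.** For all $\beta,\theta$ there is $\delta>0$ with the following property. Fix $n,m,\varepsilon$, let $k\gg n$, and let $\mathcal B$ be an equipartition into $n$ blocks. Suppose that $g_1,\dots,g_m:\Gamma^k\to[-1,1]$ satisfy $U_{2,\theta}(g_i)\ge\beta$. Then some fair embedding $\phi$ following $\mathcal B$, with expected loss at most $\varepsilon$, satisfies
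$$\mathbb E_\phi\big(\mathbb E_y\,g_i(\phi(y))\big)^2\ge\delta\quad\text{for every }i.$$

*Proof.* In the definition of $U_{2,\theta}$, the coordinates of $(x,x+h_1,x+h_2,x+h_1+h_2)$ are independent and identically distributed. Their support consists of all tuples $(a,b,a,b)$ and $(a,a,b,b)$.

Regard the last two entries as a single letter of $\Gamma^2$. The first two entries have full joint support. In each of the other two marginals, a letter $(b,b)$ is adjacent to all of $\Gamma$, and every letter of $\Gamma^2$ has a neighbour. So the inverse theorem gives $d$-structured functions $F_i$ with $|\mathbb E g_iF_i|\ge\delta_1$, where $d$ and $\delta_1$ depend only on $\beta,\theta,P$.

Apply Lemma 5 to the $F_i$. Fairness, the bound $\|F_i\|_2\le1$ and Cauchy–Schwarz give
$$\delta_1\le\Big(\mathbb E_\phi\big(\mathbb E_y\,g_i(\phi(y))\big)^2\Big)^{1/2}+\big(\mathbb E_\phi\operatorname{Var}(F_i\circ\phi)\big)^{1/2}.$$
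We can make the last term at most $\delta_1/2$, so $\delta=\delta_1^2/4$ works. ∎

The next lemma is the key step. It lowers the order of a box average, so that no higher-order inverse theorem is needed.

**Lemma 8.** For $s\ge3$ and all $\beta,\theta$ there is $\beta'>0$ with the following property. Let $n$ be large, let $\varepsilon>0$, and let $k\gg n$. If $U_{s,\theta}(f)\ge\beta$, then some fair embedding $\phi:\Gamma^n\to\Gamma^k$, with expected loss at most $\varepsilon$, satisfies
$$\mathbb E\,U_{s-1,\theta/2}(f\circ\phi)\ge\beta'.$$

*Proof.* Let $f_0$ be obtained from $f$ by a uniformly random permutation $\sigma$ of the coordinates. The random sets defining $U_{s,\theta}$ all have size at least $0.9\theta k$ with probability $1-o(1)$. By monotonicity of $\square$,
$$\mathbb E_\sigma\,\square(f_0;J_1,\dots,J_s)\ge\beta/2\tag{4}$$
for any fixed disjoint sets $J_i$ of size at most $0.9\theta k$.

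List all tuples $(I_3,\dots,I_s)$ of disjoint subsets of $[n]$ of size at most $0.9\theta n$. Suppose there are $T$ of them. Choose
$$k=k_0\gg k_1\gg\dots\gg k_T=n.$$
For $I\subseteq[n]$, let $I^{(t)}\subseteq[k_t]$ be the union of the corresponding intervals when $[k_t]$ is cut into $n$ equal intervals.

We construct functions $f_t=f_{t-1}\circ\psi_t$ on $\Gamma^{k_t}$. The embedding $\psi_t$ will follow the partition of $[k_{t-1}]$ into $k_t$ equal intervals. Conditionally on $\sigma$ and all earlier choices, it will be fair and have expected loss at most $\varepsilon/T$.

*Step $t$.* Let $(I_3,\dots,I_s)$ be the $t$-th tuple, and put $R=[n]\setminus\bigcup I_i$. First merge those of the $k_t$ intervals that lie outside $R^{(t-1)}$. This turns $f_{t-1}$ into a function $g(x,y)$, with $x$ indexed by $R^{(t-1)}$ and $y$ indexed by $\bigcup I_i^{(t)}$. For $c=(y,h_3,\dots,h_s)$, with $h_i$ supported on $I_i^{(t)}$, define
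$$g_c(x)=\prod_{e_3,\dots,e_s\in\{0,1\}}g\Big(x,\ y+\sum_{i\ge3}e_ih_i\Big).$$
The number of choices for $c$ is bounded in terms of $k_t$.

Fix disjoint $J_1,J_2\subseteq R^{(t-1)}$ of size at most $0.9\theta k_{t-1}$. Given $\sigma$, the function $g$ arises from $f_0$ by a fair map that respects the fixed intervals. Lemma 6, inequality (4) and Jensen's inequality therefore give
$$\mathbb E\,\mathbb E_c\,\square(g_c;J_1,J_2)=\mathbb E\,\square\big(g;J_1,J_2,I_3^{(t)},\dots,I_s^{(t)}\big)\ge(\beta/2)^{2^s}=:4\beta_1.$$
Random sets $J_1,J_2$ of density $\theta/2$ satisfy the size condition with probability at least $1/2$. Hence $\mathbb E\,\mathbb E_c\,U_{2,\theta/2}(g_c)\ge2\beta_1$. It follows that $U_{2,\theta/2}(g_c)\ge\beta_1$ with probability at least $\beta_1$, over $c$ and the choices made so far.

Now apply Lemma 7 on the coordinates $R^{(t-1)}$, partitioned into the remaining intervals, to all $g_c$ with $U_{2,\theta/2}(g_c)\ge\beta_1$. This is possible because $k_{t-1}\gg k_t$. Call the resulting embedding $\chi$, and set $f_t(x,y)=g(\chi(x),y)$. Then
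$$\mathbb E\,\square\big(f_t;R^{(t)},I_3^{(t)},\dots,I_s^{(t)}\big)=\mathbb E\,\mathbb E_c\big(\mathbb E_x\,g_c(\chi(x))\big)^2\ge\beta_2,\tag{5}$$
where $\beta_2>0$ depends only on $\beta,\theta,s,P$. This completes step $t$.

Apply Lemma 6 to (5) and the composition of all later embeddings. For every listed tuple and every $I_2\subseteq[n]$ disjoint from it, we get
$$\mathbb E\,\square(f_T;I_2,I_3,\dots,I_s)\ge\beta_2^{2^{s-1}}.$$
For large $n$, a random tuple $(I_3,\dots,I_s)$ of density $\theta/2$ is on the list with probability at least $1/2$. So $\beta'=\beta_2^{2^{s-1}}/2$ works, and it does not depend on $n$ or $\varepsilon$. ∎

**Corollary 9.** For $s\ge2$ and all $\beta,\theta$ there is $\delta>0$ with the following property. For all $n,\varepsilon$ and $k\gg n$, if $U_{s,\theta}(f)\ge\beta$, then some fair embedding $\phi:\Gamma^n\to\Gamma^k$ with expected loss at most $\varepsilon$ satisfies $\mathbb E_\phi(\mathbb E_yf(\phi(y)))^2\ge\delta$.

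*Proof.* The case $s=2$ is Lemma 7. For $s\ge3$, apply Lemma 8 with an intermediate dimension $n'\gg n$. With probability at least $\beta'/2$, the new function has $U_{s-1,\theta/2}\ge\beta'/2$. In that event use induction. Otherwise merge down to $n$ variables. ∎

### 2.3 The density increment

**Lemma 10.** Let $0<\tau<1$ and $s=P-1$. There is $\theta\in(0,1/s)$ with the following property. Let $x\in\Gamma^k$ be uniform, and let $M$ contain each coordinate independently with probability $\tau$. For all functions $f_c:\Gamma^k\to[-1,1]$, $c\in\Gamma$,
$$\Big|\mathbb E\prod_{c\in\Gamma}f_c(x+c\mathbf 1_M)\Big|^{2^s}\le\min_c U_{s,\theta}(f_c).$$

*Proof.* By a change of variables, it suffices to prove the bound for $f_0$. Fix a partition $[k]=B_1\cup\dots\cup B_s$. Condition on the restriction of $x+c\mathbf 1_M$ to $B_c$, for each $c=1,\dots,s$. The sets $M\cap B_c$ remain independent, and the factor containing $f_c$ no longer depends on $M\cap B_c$. By (3) and Jensen's inequality, the left side is at most
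$$\mathbb E\prod_{e\in\{0,1\}^s}f_0\Big(x+\sum_c e_ch_c\Big),\qquad h_c=c(\mathbf 1_{M\cap B_c}-\mathbf 1_{M'\cap B_c}),\tag{6}$$
where $M'$ is an independent copy of $M$.

With the other shifts fixed, (6) has the form
$$\mathbb E\,G(x)G(x+h_c)=\sum_\xi|\widehat G(\xi)|^2\prod_{a\in B_c}|1-\tau+\tau\zeta^{c\xi_a}|^2 .$$
Since $P$ is prime, the product is at most $(1-\kappa)^{|B_c\cap\operatorname{supp}\xi|}$ for some $\kappa=\kappa(P,\tau)\in(0,1)$. This is exactly the multiplier obtained when $h_c$ is uniform among vectors supported on a $\kappa$-random subset of $B_c$. Replacing the shifts in this way, one at a time, cannot decrease (6). Averaging over a uniformly random partition gives the lemma with $\theta=\kappa/s$. ∎

*Proof of Theorem 3.* Assume $\varepsilon<1$, and put $\tau=1-\varepsilon/4$. Suppose that $k'$ is large and that $A'\subseteq\Gamma^{k'}$ has density $\alpha'\ge\alpha$ but contains no line of loss at most $\varepsilon/2$. Then the random line in Lemma 10 lies in $A'$ with probability $o(1)$.

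Put $f=\mathbf 1_{A'}-\alpha'$. Telescoping and Lemma 10 give
$$U_{s,\theta}(f)\ge\big(\alpha^P/(2P)\big)^{2^s}.$$
Take $\delta=\delta(P,\alpha,\varepsilon)$ and $\phi$ from Corollary 9. The variable $Y=\mathbb E_yf(\phi(y))$ satisfies $|Y|\le1$, $\mathbb EY=0$ and $\mathbb EY^2\ge\delta$. Hence $\mathbb P(Y\ge\delta/4)\ge\delta/4$.

Let $T=\lceil4/\delta\rceil$. The expected loss can be made arbitrarily small. So, for any $n$ and $k'\gg n$, some embedding $\Gamma^n\to\Gamma^{k'}$ has loss at most $\varepsilon/(2T)$ and raises the density by at least $\delta/4$.

Suppose that $A$ contains no line of loss at most $\varepsilon$. Apply this step $T$ times, along large dimensions $k\gg k_1\gg\dots\gg k_T$. The total loss never exceeds $\varepsilon/2$, so no pullback of $A$ contains a line of loss at most $\varepsilon/2$, and the step always applies. The final density exceeds $1$, a contradiction. ∎

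## 3. The construction

We turn geometric configurations into graphs by a standard sparsification, used in this setting by Balogh and Lenz [1]. Let $X$ be a finite probability space. Call $\mathcal T\subseteq X^p$ *$\alpha$-unavoidable* if every subset of measure at least $\alpha$ contains all entries of some tuple in $\mathcal T$.

**Lemma 11.** Let $\mathcal T$ be $\alpha$-unavoidable and let $n$ be large. Label $n$ vertices by elements of $X$, using each $x$ exactly $\mathbb P(x)n+O(1)$ times. There is a graph on these vertices with $\alpha_p\le2\alpha n$ in which every clique of size at least two lies in a $p$-tuple of distinct vertices whose labels form a member of $\mathcal T$.

*Proof.* Select each such $p$-tuple independently with probability $n^{1-p}\log n$. In any set of at least $2\alpha n$ vertices, the labels occurring at least $\alpha n/(2|X|)$ times have measure at least $\alpha$. So the set contains $\Omega(n^p)$ eligible tuples. By Chernoff's bound and a union bound, with high probability every such set contains at least $n$ selected tuples.

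The expected number of pairs of selected tuples sharing two or more vertices is $O(\log^2n)$. The expected number of triples meeting pairwise in three distinct vertices is $O(\log^3n)$. Delete one tuple from each of these configurations, and turn each remaining tuple into a clique. Every clique with at least two vertices then lies within one tuple. ∎

In particular, there are $K_{p+1}$-free graphs with $\alpha_p=o(n)$.

**Proposition 12.** Let $1\le j<p$ and $0<\gamma<1$. For large $n$ there is a $K_{2p-j+1}$-free graph on $W\cup Z$ with $|W|=|Z|=n$, $\alpha_p\le\gamma n$ and $e(W,Z)\ge(1-j/p-\gamma)n^2$.

*Proof.* For $j\ge p/2$ this is [13, Theorem 1.1]. Assume that $j<p/2$.

*Parameters.* Take a large prime $P$. Let $S\subset\mathbb C$ be a closed sector with apex $0$ and angle $2\pi(j/p+2/P)<\pi$. It is a convex cone, so $S+S\subseteq S$.

Put $\omega=e^{2\pi i/p}$, $\zeta=e^{2\pi i/P}$, and $c_b=\lfloor bP/p\rfloor$ for $0\le b<p$. The angle between $\zeta^{c_b}$ and $\omega^b$ is at most $2\pi/P$. Hence, for every $u\in\mathbb C$,
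$$\#\{b:\omega^bu\in S\}\ge j\quad\text{and}\quad\#\{b:\zeta^{c_b}u\in S\}\ge j.\tag{7}$$

Since $P$ is large, we can choose $\eta>0$ such that a standard complex Gaussian has distance more than $2\eta$ from $S$ with probability at least $1-j/p-\gamma/2$.

Put $\alpha=\gamma/4$. By Gaussian concentration there is $C$, independent of $k$, such that every subset of $\mathbb C^k$ of Gaussian measure at least $\alpha/2$ has a $C$-neighbourhood of measure greater than $1-1/p$. Choose $\varepsilon>0$ with $(C+\eta)\sqrt\varepsilon\le\eta$, and take $k$ from Theorem 3.

*The side $Z$.* On $\mathbb Z_P^k$, use the tuples
$$(z+c_b\mathbf 1_M)_{0\le b<p}\quad\text{with }|M|\ge(1-\varepsilon)k.$$
They are $\alpha$-unavoidable by Theorem 3.

*The side $W$.* Condition a standard Gaussian vector in $\mathbb C^k$ to lie in a ball of measure at least $1-\gamma/4$. Round it to a finite set $X$, moving it by at most $\eta$. Use the tuples $(w_0,\dots,w_{p-1})\in X^p$ for which some $w\in\mathbb C^k$ satisfies
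$$\|w_b-\omega^bw\|\le C+\eta\quad\text{for all }b.$$
If a subset of $X$ has measure at least $\alpha$, then its $(C+\eta)$-neighbourhood has Gaussian measure greater than $1-1/p$. This neighbourhood therefore contains all $p$ points $\omega^bw$ for some $w$. So these tuples are also $\alpha$-unavoidable.

Apply Lemma 11 to define the graphs on $W$ and $Z$. Their union has $\alpha_p\le4\alpha n=\gamma n$.

*Cross edges.* Put
$$B(w,z)=k^{-1/2}\sum_{a=1}^k w(a)\zeta^{z(a)}.$$
Join vertices with labels $w$ and $z$ when $\operatorname{dist}(B(w,z),S)>\eta$. For fixed $z$, the map $B(\cdot,z)$ is $1$-Lipschitz and sends a standard Gaussian vector to a standard complex Gaussian. The cross density is therefore at least $1-j/p-\gamma$ for large $n$.

*Cliques.* Both sides are $K_{p+1}$-free. So a clique of size $2p-j+1$ has at least $p-j+1\ge2$ vertices on each side. These vertices lie in tuples with labels $(w_b)$ and $(z+c_b\mathbf 1_M)$, and the clique omits fewer than $j$ vertices from each tuple.

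Write $B(\cdot,z)=u(\cdot)+v(\cdot)$, where $u$ is the sum over $a\notin M$ and $v$ is the sum over $a\in M$. Then
$$B(w_b,z+c\mathbf 1_M)=u(w_b)+\zeta^cv(w_b).$$
The linear functional $u$ has norm at most $\sqrt\varepsilon$. Hence $|u(w_b)-\omega^bu(w)|\le\eta$, where $w$ is the vector associated with the tuple $(w_b)$.

By (7), the clique contains a vertex $w_b$ with $\omega^bu(w)\in S$. By (7) again, it contains a vertex $z+c_{b'}\mathbf 1_M$ with $\zeta^{c_{b'}}v(w_b)\in S$. The value of $B$ on this pair is within $\eta$ of $S+S\subseteq S$. So these two vertices are not adjacent, a contradiction. ∎

*Proof of Theorem 1(a).* If $j=0$, take the complete join of $t$ equally large $K_{p+1}$-free graphs with $\alpha_p=o(n)$.

If $j>0$, take $t-2$ such graphs on $m$ vertices each. Join them completely to one another and to the graph of Proposition 12 with sides of size about $pm/(p+j)$. The clique number is at most $pt-j=q-1$. There are about $\lambda^*m$ vertices, and the number of ordered non-adjacent pairs is at most
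$$\Big(t-2+2\Big(\frac p{p+j}\Big)^2\Big(1+\frac jp\Big)+O(\gamma)\Big)m^2=(\lambda^*+O(\gamma))m^2.$$
Letting $\gamma\to0$ gives $\varrho_p(q)\ge1-1/\lambda^*$. ∎

## 4. Matching upper bounds

### 4.1 Admissible vectors

The reduction to weighted graphs in this subsection follows the approach of [8, 13].

Let $N=(\nu_{ih})$ be a symmetric $k\times k$ matrix with entries in $[0,1]$ and unit diagonal. Call $a\in\mathbb Z_{\ge0}^k$ *admissible* if its support can be ordered so that the following holds for each $i$ in the support. Start with $f=p$, and apply the map
$$f\mapsto f-\lfloor f\nu_{hi}\rfloor$$
once for each $h$ preceding $i$, in some order that may depend on $i$. The result must be at least $a_i$.

Write $|a|=\sum_i a_i$. The maps above are monotone on the integers and never increase $f$. Thus decreasing coordinates preserves admissibility.

For a graph $G$ on $n$ vertices, we obtain $N$ from the degree form of the regularity lemma with parameters $\varepsilon\ll\gamma$. That lemma gives equally large clusters $V_1,\dots,V_k$ covering all but $\varepsilon n$ vertices, where $k\le K(\varepsilon)$. After deleting at most $(\gamma+\varepsilon)n$ edges at each vertex, the clusters are independent, and each pair is $\varepsilon$-regular with density $d_{ih}$ equal to $0$ or at least $\gamma$. Put $d_{ii}=0$ and
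$$\nu_{ih}=\min\{1,\ 1-d_{ih}+\gamma\}.$$

**Lemma 13.** Suppose that $\varepsilon\ll\gamma,c,1/p,1/q$, and that $\alpha_p(G)\le\alpha n$ with $\alpha\ll\varepsilon,1/K$. Let $a$ be admissible with $|a|\le q$. For any sets $U_i\subseteq V_i$ with $|U_i|\ge c|V_i|$, there is a clique with $a_i$ vertices in each $U_i$.

*Proof.* Let $i$ be last in the ordering. All but $q\varepsilon|V_i|$ vertices of $U_i$ have at least $(d_{hi}-\varepsilon)|U_h|$ neighbours in each earlier $U_h$. Choose a $K_p$ among them.

Process the earlier indices $h$ in the order prescribed for $i$. Since $a_i>0$, each has $\nu_{hi}<1$. If the current clique has $f$ vertices, then a vertex of $U_h$ misses at most $f(\nu_{hi}-\gamma/2)$ of them on average. By Markov's inequality, at least a $\gamma/2$ fraction of $U_h$ misses at most $\lfloor f\nu_{hi}\rfloor$ of them.

Hence some $f-\lfloor f\nu_{hi}\rfloor$ vertices of the clique have at least $2^{-p-1}\gamma|U_h|$ common neighbours in $U_h$. Keep these vertices, and replace $U_h$ by their common neighbourhood. At the end, at least $a_i$ vertices remain. Continue by induction on the size of the support. ∎

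### 4.2 A surplus lemma

The *graph of $N$* joins distinct $i,h$ when $\nu_{ih}>0$.

**Lemma 14.** Suppose that the off-diagonal entries of $N$ are fractions in $[0,1)$ with denominators at most $p$. Suppose also that the graph of $N$ is connected with at least three vertices, and that $Nx=\mathbf 1$ for a positive vector $x$. Then some admissible vector has size at least $p\sum_i x_i+1$.

*Proof.* Let $y$ minimise $x_y$. Start with $f(z)=p$ for all $z$. Repeatedly pick an unpicked vertex $h$ with largest $f(h)$, picking $y$ only if it is the unique choice. Set $a_h=f(h)$, and decrease $f(z)$ by $\lfloor f(z)\nu_{hz}\rfloor$ for every unpicked $z$. The resulting vector $a$ is positive and admissible.

For $h\ne z$, let $t_{hz}$ be $a_h\nu_{hz}$ minus the decrease in $f(z)$ when $h$ is picked. Then $t_{hz}\ge0$, and the rule for ties gives $t_{yz}\ge\nu_{yz}$.

Put $t'_{yz}=t_{yz}-\nu_{yz}$, and $t'_{hz}=t_{hz}$ for $h\ne y$. Each of these *terms* $t'_{hz}$ is either $0$ or at least $1/p$. Let $E$ be their sum. Since $Nx=\mathbf 1$,
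$$|a|-p\sum_z x_z=\sum_{h\ne z}t_{hz}x_z\ge(1-x_y)+Ex_y\ge0.$$
We are done if $E\ge1$, or if some admissible vector has size greater than $|a|$. Assume that neither holds.

For a vertex $w$ with an earlier neighbour, let $S_w$ be the sum of $\nu_{hw}$ over earlier $h$. Then $1\le a_w\le p-1$ and $S_w\ge(p-a_w)/p$. Moreover:

$(*)$ If $w$ has at least two earlier neighbours and $a_w=1$, then $S_w\ge1$.

Indeed, if $S_w<1$, then the largest of these entries is below $1-1/p$ and the others are below $1/2$. Applying the largest first would allow $a_w=2$.

*Case 1: every edge contains $y$.* The graph is a star. Pick its leaves in decreasing order of their entries $\nu_1\ge\nu_2\ge\cdots$, and pick $y$ last. Then
$$E=\big(pS_y-(p-a_y)\big)+(a_y-1)S_y,$$
where the first bracket equals $\sum_h t_{hy}$.

If $a_y=1$, then $(*)$ gives $E\ge1$. If $a_y=p-1$, then $S_y\ge2/p$ gives $E\ge1$.

Otherwise $(a_y-1)S_y\ge(p-2)/p$. Also $\nu_1>1/p$, since $a_y=p-1$ when all entries equal $1/p$. The first two leaves therefore contribute at least
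$$(p\nu_1-\lfloor p\nu_1\rfloor)+\lfloor p\nu_1\rfloor\nu_2\ge2/p$$
to the bracket. Again $E\ge1$, a contradiction.

*Case 2: some edge $uz$ avoids $y$.* Pick $u$ first. The terms $t'_{zh}$ with $h$ earlier than $z$ sum to $a_zS_z\ge1-1/p$. Hence all other terms vanish, and $a_zS_z<1$.

It follows that $a_z(p-a_z)<p$, so $a_z\in\{1,p-1\}$. Moreover, $u$ is the only earlier neighbour of $z$. Otherwise $(*)$ or the bound $S_z\ge2/p$ would give $a_zS_z\ge1$.

Since all other terms vanish, every other edge has $y$ as its later end. Such an edge exists, so $a_y=1$. All vertices other than $y$ and $z$ have value $p$.

For a neighbour $h$ of $y$, the equality $t_{hy}=0$ means that $f(y)=a_h$ when $h$ is picked, and that $a_h\nu_{hy}$ is a positive integer. In particular, $y$ has exactly one neighbour $h$ with $a_h=p$.

If $z$ is also a neighbour of $y$, then $a_z=p-1\ge2$, $\nu_{hy}=1/p$ and $\nu_{zy}=(p-2)/(p-1)$. This contradicts $(*)$.

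Otherwise, by connectivity, the graph is the path $z,u,y$. The ordering $z,y,u$ then gives an admissible vector of size at least $2p+1>|a|$, a contradiction. ∎

*Proof of Theorem 1(b).* Let $G$ be $K_q$-free with $\alpha_p(G)\le\alpha n$, and form $N$ as in Section 4.1. Round each entry down to the nearest fraction with denominator at most $p$. This does not change admissibility. By Lemma 13, every admissible vector has size at most $q-1$.

Let $1/\lambda$ be the minimum of $x^TNx$ over probability vectors $x$. The uniform vector shows that $G$ has density at most $1-1/\lambda+O(\gamma)$. It suffices to prove that $\lambda\le\lambda^*$.

Choose a minimiser with smallest support, and restrict $N$ to that support. Every off-diagonal entry is now less than $1$. Otherwise the form would be linear in some direction $e_i-e_h$, and we could shrink the support. By optimality, after rescaling we have $Nx=\mathbf 1$, $x>0$ and $\sum_i x_i=\lambda$.

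Define
$$\sigma(u)=\frac{u(p-u)}{p+u}\qquad(0\le u\le p).$$
Then $p\lambda^*=q-1-\sigma(j)$, and our hypothesis says that $\sigma(j)\le1$. The function $\sigma$ is concave and vanishes at both endpoints. So its $p$-periodic extension is subadditive: use concavity of $\sigma(u)$ when the two arguments sum to at most $p$, and of $\sigma(p-u)$ otherwise.

On each component $X$ of the graph of $N$, choose an admissible vector $a$ as follows, and call $|a|-p\sum_{i\in X}x_i$ its *surplus*.

- A single vertex gives size $p$ and surplus $0$.
- An edge with entry $\nu$ gives size $2p-u$, where $u=\lfloor p\nu\rfloor$. Its surplus is $2p-u-2p/(1+\nu)\ge\sigma(u)$.
- A larger component gives surplus at least $1$, by Lemma 14.

The sum of these vectors is admissible. If its size is at most $q-2$, or if some component has at least three vertices, then $p\lambda\le q-2\le p\lambda^*$.

Otherwise the size is $q-1$, and the numbers $u$ sum to $j$ modulo $p$. By subadditivity, the total surplus is at least $\sigma(j)$. Again $\lambda\le\lambda^*$. ∎

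## 5. Clique factors

We use admissible vectors with $p=\ell$. For an admissible $a$ and an index $y$, define a vector $a^y$ by
$$a^y_y=\ell,\qquad a^y_i=a_i-\lfloor a_i\nu_{iy}\rfloor\quad(i\ne y).$$
This vector is admissible: put $y$ first in the ordering, and apply its map last. Its size is $|a|+\ell-L(a,y)$, where
$$L(a,y)=\sum_i\lfloor a_i\nu_{iy}\rfloor\le(Na)_y.$$
Let $H$ be the graph on $[k]$ that joins two indices when both lie in the support of an admissible vector of size $r+1$.

**Lemma 15.** Suppose that the largest row sum $\Delta$ of $N$ is less than $k\ell/r$.

(a) The vector $\mathbf 1$ is a nonnegative combination of admissible vectors of size $r$.

(b) If also $\Delta<k/2$, then $H$ is connected.

*Proof.* (a) Minimise $\Lambda=\sum_a\lambda_a$ subject to $\sum_a\lambda_aa=\mathbf 1$ and $\lambda_a\ge0$, where $a$ ranges over admissible vectors with $1\le|a|\le r$. Unit vectors make this feasible, and clearly $\Lambda\ge k/r$. Call $a$ *used* if $\lambda_a>0$ in a fixed optimal solution. For each $y$,
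$$\sum_a\lambda_aL(a,y)\le(N\mathbf 1)_y<\ell\Lambda .$$
Hence
$$\text{for every }y,\text{ some used }a\text{ satisfies }L(a,y)\le\ell-1.\tag{8}$$

By linear programming duality, there is $w\in\mathbb R^k$ with $\sum_i w_i=\Lambda$ and $w\cdot a\le1$ for every $a$ in the program. Equality holds for used $a$.

Suppose that $\Lambda>k/r$. Choose $y$ maximising $w_y$, so that $w_y>1/r$, and take $a$ from (8). Lower the $y$-coordinate of $a^y$ to $L(a,y)+1$. The resulting admissible vector $b$ has $|b|=|a|+1$ and $w\cdot b\ge1+w_y$.

This is impossible if $|b|\le r$. If $|b|=r+1$, remove one unit of least weight. The remaining weight is at least $r(1+w_y)/(r+1)>1$, which is also impossible. Thus $\Lambda=k/r$, and every used vector has size $r$.

(b) By (a) and (8), every index lies in the support of an admissible vector of size at least $r+1$. Any such support lies within one component of $H$.

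Let $X$ be a component, and let $a$ be a largest admissible vector supported in $X$. Its size $s$ is at least $r+1$. For $y\in X$, maximality gives $L(a,y)\ge\ell$.

For $y\notin X$ we have $L(a,y)\ge\ell+s-r$. Otherwise $a^y$ would have size at least $r+1$, and its support would contain $y$ and meet $X$. Summing over $y$ gives
$$k\ell+(k-|X|)(s-r)\le s\Delta=r\Delta+(s-r)\Delta<k\ell+(s-r)k/2.$$
So every component has more than $k/2$ vertices, and $H$ is connected. ∎

**Corollary 16.** For all $\mu,\xi>0$ there is $\alpha>0$ such that the following holds for large $n$. Every $n$-vertex graph with $\delta(G)\ge(1-\ell/r+\mu)n$ and $\alpha_\ell(G)\le\alpha n$ has disjoint copies of $K_r$ covering all but at most $\xi n$ vertices.

*Proof.* Form $N$ with $\varepsilon\ll\gamma,c\ll\mu,\xi$. Its row sums are less than $k\ell/r$. Take the combination in Lemma 15(a). For each $a$, use Lemma 13 to choose $\lfloor(1-c)\lambda_a|V_1|\rfloor$ cliques of type $a$, all disjoint. At most $(c+\varepsilon)n+O(1)$ vertices remain. ∎

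An *$(S,t)$-absorber* for an $r$-set $S$ is a set $A_S$ of $rt$ other vertices such that both $A_S$ and $A_S\cup S$ span $K_r$-factors.

**Absorbing lemma** ([15, Lemma 2.2]). *For all $r,t,\eta$ there is $\xi>0$ such that the following holds for large $n$. Suppose that every $r$-set $S$ in an $n$-vertex graph has $\eta n$ disjoint $(S,t)$-absorbers. Then there is a set $A$ with $|A|\le\eta n$ such that $A\cup R$ spans a $K_r$-factor whenever $R$ is disjoint from $A$, $|R|\le\xi n$ and $r$ divides $|A\cup R|$.*

*Proof of Theorem 2.* We build absorbers by the reachability method of [14], as in [6]. Choose
$$1/n\ll\alpha\ll\xi\ll\eta\ll\beta\ll1/K\ll\varepsilon\ll\gamma\ll\mu,1/r.$$
Form $N$ as in Section 4.1, and write $m=|V_1|$ and $\varrho=\varrho_\ell(r-1)$. For every $i$,
$$\sum_h d_{ih}\ge(\delta_0+\mu/2)k.\tag{9}$$
Since $\delta_0\ge\max\{1-\ell/r,1/2\}$, Lemma 15 shows that $H$ is connected. We will also use the inequality $2-1/\delta_0\ge\varrho$.

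Call $u\in V_i$ *good* if it has at least $\gamma m/2$ neighbours in $V_h$ for all but $\sqrt\varepsilon k$ of the indices $h$ with $d_{ih}>0$. By regularity, all but $\sqrt\varepsilon m$ vertices of each cluster are good. Let $U$ be the set of good vertices.

A *link* between two vertices is a $K_{r-1}$ in their common neighbourhood in $U$.

*Links within a cluster.* Fix a good $u\in V_i$. Call another vertex $u'\in V_i$ a *partner* of $u$ if
$$|N_G(u)\cap N_G(u')\cap V_h|\ge\gamma^2m/4\tag{10}$$
for all but $2\sqrt\varepsilon k$ of the indices $h$ with $d_{ih}>0$. By regularity, all but $\sqrt\varepsilon m$ of the other vertices of $V_i$ are partners of $u$.

We claim that $u$ and a partner $u'$ have a link avoiding any given set of $\beta n$ vertices. Put $w_h=d_{ih}$ if (10) holds, and $w_h=0$ otherwise. Then $\sum_h w_h\ge\delta_0k$ by (9).

In each $V_h$, choose $\lfloor\gamma^2w_hm/8\rfloor$ good common neighbours outside the forbidden set. Their union $Y$ has size at least $\gamma^2n/20$. By regularity, (9) and the bound $w_h\le1$, its edge density is at least
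$$1-\frac{\sum_{h,h'}w_hw_{h'}(1-d_{hh'})}{(\sum_hw_h)^2}-2\varepsilon\ \ge\ 1-\frac{1-\delta_0-\mu/2}{\delta_0}-2\varepsilon\ \ge\ \varrho+\frac\mu4 .$$
By the definition of $\varrho$, the set $Y$ contains a $K_{r-1}$. This proves the claim.

Any two good vertices in one cluster have at least $m/2$ common good partners. So they can be joined by two consecutive links.

*Links between clusters.* If $ih\in E(H)$, then Lemma 13 gives a $K_{r+1}$ in $U$ that meets both $V_i$ and $V_h$ and avoids any given set of $\beta n$ vertices. This clique consists of a vertex of $V_i$, a vertex of $V_h$, and a link between them.

*Absorbers.* Since $H$ is connected, any distinct $u,v\in U$ are joined by a chain of at most $3k$ links. We can choose the links and intermediate vertices to be disjoint, to lie in $U$, and to avoid any given set of $\beta n/2$ other vertices. If $C$ is their union, then both $C\cup\{u\}$ and $C\cup\{v\}$ span $K_r$-factors.

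Given an $r$-set $S\subseteq U$, choose a copy $Q$ of $K_r$ in $U\setminus S$. Match the vertices of $S$ to those of $Q$ by disjoint chains. The set $Q$ together with the $r$ sets $C$ is an absorber for $S$. Pad it with disjoint copies of $K_r$ to size $rt$, where $t=3Kr+1$.

Repeating greedily gives $\eta n$ disjoint $(S,t)$-absorbers in $U$. The absorbing lemma, applied to $G[U]$, gives a set $A\subseteq U$ with $|A|\le\eta n$. It absorbs any set of at most $\xi n$ further vertices of $U$, subject to divisibility.

*Completing the factor.* Every set of at least $\delta_0n$ vertices has density at least
$$1-\frac{1-\delta_0-\mu}{\delta_0}\ge\varrho+\mu,$$
and so contains a $K_{r-1}$. Thus every vertex lies in a $K_r$ that avoids any given $\mu n$ other vertices. We can therefore cover the at most $2\sqrt\varepsilon n$ vertices outside $U$ by disjoint copies of $K_r$ that avoid $A$.

Remove these copies and $A$. Corollary 16 covers the remaining graph apart from a set $R\subseteq U$ with $|R|\le\xi n$. Since $r$ divides $n$, it divides $|A\cup R|$. So $A\cup R$ spans a $K_r$-factor, which completes a $K_r$-factor of $G$. ∎
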